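\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\e{\epsilon}
\def\th{\theta}
\def\p{\partial}
\def\na{\nabla}
\def\ls{\lesssim}
\def\bT{\mathbb T}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\fe{\mathfrak e}
\def\bu{\boldsymbol u}
\def\bU{\bar U}
\def\av#1{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks

\begin{document}
\title[Compressible Prandtl--Batchelor flows in a disc]
{Vanishing viscosity limit of the 2D stationary compressible Navier--Stokes equations in a disc at subsonic and supersonic Mach numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

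\begin{abstract}
We justify the Prandtl--Batchelor theory for a stationary barotropic gas in a disc whose wall slides with an arbitrary smooth positive speed. For every subsonic Mach number, and for almost every supersonic one below the threshold at which a vacuum forms, we construct Navier--Stokes solutions at all small viscosities which converge to the rigid rotation given by the Batchelor--Wood formula. The boundary layer need not be small. In the supersonic case the limit is a smooth transonic flow with a closed sonic line, and acoustic waves produce small divisors. Some Mach numbers have to be excluded: on a dense set of supersonic values the boundary-layer expansion fails, even for wall speeds arbitrarily close to a constant.
\end{abstract}
\maketitle

\section{Introduction}

In the disc $B=\{x\in\mathbb R^2:|x|<R\}$ we study the stationary compressible Navier--Stokes equations
\begin{equation}\label{ns}
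\left\{\begin{aligned}
&\rho^\e\bu^\e\cdot\na\bu^\e+\na p(\rho^\e)=\e^2\cL\bu^\e,\qquad \cL:=\Delta+\lambda\na\dv,\\
&\dv(\rho^\e\bu^\e)=0,
\end{aligned}\right.
\end{equation}
subject to
\begin{equation}\label{bc}
\bu^\e=a(\th)e_\th,\qquad \av{\rho^\e}=\rho_w\qquad\text{on } r=R.
\end{equation}
Here $(r,\th)$ are polar coordinates and $\av{\cdot}$ is the mean in $\th$. The pressure is $p=\rho^\gamma/\gamma$ with $1\le\gamma<3$, and the shear and bulk viscosities are $\e^2$ and $\lambda\e^2$, with $\lambda\ge0$. The wall speed $a$ is smooth and positive. The constant $\rho_w>0$ fixes the amount of gas, in place of the total mass. We write $c^2=p'(\rho)$, let $h$ be the enthalpy, $h'=p'/\rho$, and put $\kappa=d\rho/dh=\rho/c^2$. The Mach number of the data is
\[
M=\av{a^2}^{1/2}/c(\rho_w).
\]

Every circular flow, with a suitable radial density, solves \eqref{ns} for $\e=0$. So one has to ask which Euler flow is selected as $\e\to0$, and whether Navier--Stokes solutions converging to it exist. For incompressible fluids this is the subject of the Prandtl--Batchelor theory. Our aim is to answer the question for a gas.

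\medskip
{\bf\noindent The limiting Euler flow}

The candidate is the rigid rotation whose speed at the wall is $\av{a^2}^{1/2}$, as in the Batchelor--Wood formula. Its density is positive exactly when
\[
M<M_\gamma:=\sqrt{2/(\gamma-1)}\qquad(M_1=\infty),
\]
which we assume. Define $\rho_*(r)$ by $\rho_*(0)=1$ and $\frac{d}{dr}h(\rho_*)=r$, and let $h_*,c_*,\kappa_*$ be the corresponding values of $h,c,\kappa$. Then $c_*^2=1+\frac{\gamma-1}2r^2$, and $m(r):=r^2/c_*^2$ satisfies
\begin{equation}\label{base}
r\rho_*'=m\rho_*,\qquad rm'=2m-(\gamma-1)m^2 .
\end{equation}
The map $R\mapsto\sqrt{m(R)}$ is a diffeomorphism from $(0,\infty)$ to $(0,M_\gamma)$. After a change of units, which multiplies $\e$ by a constant, we may therefore suppose that
\begin{equation}\label{norm}
\av{a^2}=R^2,\qquad \rho_w=\rho_*(R),\qquad M^2=m(R).
\end{equation}
The limiting flow is now $(\rho_*,x^\perp)$ with $x^\perp=re_\th$, and the radius encodes the Mach number.

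For $n\ge3$, stationary acoustic waves with angular dependence $e^{in\th}$ are described by the solution of
\begin{equation}\label{Sn}
\Big(\frac{\rho_*}{r^3}S_n'\Big)'=(n^2-4)\frac{\rho_*(1-m)}{r^5}S_n,\qquad S_n=r^{n+2}(1+O(r^2))\quad(r\to0).
\end{equation}
We call $M$ \emph{resonant} if $S_n'(R)=0$ for some $n\ge3$. We call it \emph{admissible} if there is $c_0>0$ such that
\begin{equation}\label{dio}
|S_n'(R)|\ge c_0n^{-1}|S_n(R)|\qquad\text{for all }n\ge3 .
\end{equation}

\medskip
{\bf\noindent Statement of the main results}

Put $t=R\th$, $\zeta=(R-r)/\e$ and $\mu=1/\rho_w$. The stream function $\Phi(\th,\zeta)$ of the leading boundary layer solves
\begin{equation}\label{prandtl}
\Phi_\zeta\Phi_{\zeta t}-\Phi_t\Phi_{\zeta\zeta}=\mu\Phi_{\zeta\zeta\zeta},\qquad
(\Phi,\Phi_\zeta)|_{\zeta=0}=(0,a),\qquad \Phi_\zeta|_{\zeta=\infty}=R .
\end{equation}
Lemma \ref{lemP} gives a solution for which $\bU:=\Phi_\zeta\ge\min a$ and $U_0:=\bU-R$ decays exponentially. Fix a smooth cut-off $0\le\chi(r)\le1$, equal to $0$ for $r\le R/2$ and to $1$ near $r=R$.

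\begin{theorem}\label{thm1}
Every $M\in(0,1)$ and almost every $M\in(1,M_\gamma)$ is admissible. Let $M$ be admissible and let $a$ be any smooth positive function, normalized as in \eqref{norm}. Then there are $\e_0,C>0$ such that for $0<\e<\e_0$ problem \eqref{ns}--\eqref{bc} has a solution $(\rho^\e,\bu^\e)\in H^2\times H^3$ with
\begin{equation}\label{main}
\|\bu^\e-x^\perp-\chi(r)U_0(\th,\zeta)e_\th\|_{L^\infty(B)}+\|\rho^\e-\rho_*\|_{L^\infty(B)}\le C\e .
\end{equation}
Moreover $\bu^\e\to x^\perp$ in $C^1_{\rm loc}(B)$.
\end{theorem}

\begin{theorem}\label{thm2}
The resonant Mach numbers form a countable dense subset of $(1,M_\gamma)$. Suppose $S_n'(R)=0$, and let $a^2=R^2+\delta\cos n\th$ with $\delta\neq0$ small. Then no sequence of solutions of \eqref{ns}--\eqref{bc} with $\e\to0$ satisfies \eqref{main} with a fixed $C$.
\end{theorem}

\begin{remark}
For $M>1$ the limit is subsonic inside the circle $r^2=2/(3-\gamma)$ and supersonic outside it. Theorem \ref{thm1} does not assert uniqueness. Theorem \ref{thm2} disproves the estimate \eqref{main} at resonance, but it does not exclude convergence at a slower rate.
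\end{remark}

The selection principle goes back to Prandtl \cite{Pr}, Batchelor \cite{Ba}, Feynman--Lagerstrom \cite{FL} and Wood \cite{Wo}. Kim \cite{Kim} and Drivas--Iyer--Nguyen \cite{DIN} constructed periodic boundary layers of small amplitude. Fei--Gao--Lin--Tao \cite{FGLT1,FGLT2} proved the vanishing viscosity limit in a disc and in an annulus for wall speeds close to a constant. Their result on the disc is the closest to ours. Gao--Lin--Zhao \cite{GLZ} extended it to MHD, and Gui--Xie--Xu \cite{GXX} studied the selection without assuming closed streamlines. All these works concern incompressible flow.

Steady Prandtl expansions around a prescribed outer flow were justified by Guo--Nguyen \cite{GN} over a moving plate and by Guo--Iyer \cite{GI} over a plate at rest. For a gas, Guo--Wang \cite{GW} justified the expansion locally in the streamwise variable, and Li--Yang--Zhang \cite{LYZ} proved the structural stability of subsonic shear layers. At the inviscid level, Morawetz \cite{Mo1} showed that smooth transonic flows past profiles are structurally unstable, whereas Weng--Xin--Yuan \cite{WXY} proved stability results for transonic spiral flows in an annulus. We know of no earlier construction of compressible Prandtl--Batchelor flows with a nontrivial boundary layer, at any Mach number.

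We use the following notation.
\begin{itemize}
\item $f\ls g$ means $f\le Cg$ with $C$ independent of $\e$, and $\|\cdot\|$ is the norm of $L^2(B)$. We put $d=R-r$.
\item A vector field is written $w=ue_\th+ve_r$. The operator $\p_\th$ and Fourier projections act on the polar components, so they commute with $\na$, $\dv$ and $\cL$. We write $f_{\neq}=f-\av f$.
\item The Euler operator linearized at $(\rho_*,x^\perp)$, acting on perturbations $(w,s)$ of velocity and enthalpy, is
\[
\cA(w,s)=\big(\p_\th w+2w^\perp+\na s,\ \ \dv(\rho_*w)+\kappa_*\p_\th s\big).
\]
\end{itemize}

\medskip
{\bf\noindent Strategy of proving Theorem \ref{thm1}}

As in \cite{FGLT1}, we build an approximate solution of high order and invert the linearized operator with a polynomial loss in $\e$. The estimates of \cite{GN,FGLT1} rely on the ellipticity of the inviscid operator, which is lost when $M>1$. We replace them by three arguments.

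First, a multiplier in the spirit of Morawetz \cite{Mo2} bounds solutions of the inviscid problem by their Cauchy data at the wall, uniformly in the frequency. So the viscous damping at the wall reaches every acoustic wave. Second, we show that solutions of the linearized equations are compact in the boundary layer. Together with uniqueness for the linearized Prandtl equation, this removes any smallness condition on $a$. Third, we divide the energy multiplier by the angular velocity, a device related to the quotient estimates of \cite{GI}. The singular terms then combine into one term containing the Bernoulli function, which can be integrated by parts.

Section \ref{sec2} reduces Theorem \ref{thm1} to two propositions and proves Theorem \ref{thm2}. Section \ref{sec3} contains the linear estimates, and Section \ref{sec4} constructs the approximate solution. The Appendix describes the admissible and the resonant Mach numbers.

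\section{Preliminaries and proofs of the main theorems}\label{sec2}

Except in Section \ref{sec22} and the Appendix, $M$ is admissible. The next proposition is proved in Section \ref{sec4}.

\begin{proposition}\label{propapp}
For every $N\ge3$ and all small $\e$ there is a smooth pair $(\rho,U)$ satisfying \eqref{bc} and
\[
\dv(\rho U)=0,\qquad \|\cR\|_{C^1}\ls\e^N,\qquad \cR:=U\cdot\na U+\na h(\rho)-\e^2\rho^{-1}\cL U .
\]
It has the form
\begin{equation}\label{form}
\begin{gathered}
U=\Omega x^\perp+Z,\qquad \Omega=1+\mathsf U/r\gtrsim1,\qquad Z=\e w_1+\e^2w'+\e\mathsf Ve_r,\\
h(\rho)=h_*+\e s_1+\e^2s'+\e\mathsf H .
\end{gathered}
\end{equation}
Here $w_1,s_1$ are smooth and independent of $\e$, $\av{w_1\cdot e_r}=0$, and $\|(w',s')\|_{C^4}\ls1$. The functions $\mathsf U,\mathsf V,\mathsf H$ vanish for $r\le R/2$, and for some $\sigma>0$
\[
|\p_\th^i(\e\p_r)^j(\mathsf U,\mathsf V,\mathsf H)|\ls\fe^4\quad(i+j\le4),\qquad \fe:=e^{-\sigma d/\e}.
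\]
Finally, $\mathsf U=\chi U_0+O(\e)$ uniformly. In the variables $(\th,\zeta)$ we have $r\Omega=\bU+O(\e)$ and $\e^{-1}Z\cdot e_r=\Phi_t+O(\e)$ in $C^2$ on bounded sets.
\end{proposition}

From now on $\kappa=\kappa(\rho)$ and $Z^r=Z\cdot e_r$. It follows from \eqref{form} that
\begin{equation}\label{bounds}
\begin{gathered}
|(Z,\rho-\rho_*,\kappa-\kappa_*)|\ls\e,\qquad |\na(Z,\rho-\rho_*,\kappa-\kappa_*)|\ls\e+\fe^4,\\
|\cL U|\ls\e+\e^{-2}\fe^4,\qquad |\na U|+|\na^2\rho|\ls1/d .
\end{gathered}
\end{equation}
We look for a solution $\bu^\e=U+w$, $\rho^\e=\rho+\kappa s$. Put $q=\e^2\kappa\rho^{-2}\cL U$ and consider, for a given field $\tilde w$, the linear system
\begin{equation}\label{lin}
\left\{\begin{aligned}
&U\cdot\na w+w\cdot\na U+\na s-\e^2\rho^{-1}\cL w+qs=f,\\
&\dv\big(\rho w+\kappa s(U+\tilde w)\big)=g,\\
&w=0,\quad\av{\kappa s}=0\quad\text{on }r=R .
\end{aligned}\right.
\end{equation}
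Problem \eqref{ns}--\eqref{bc} is equivalent to \eqref{lin} with $\tilde w=w$, $g=0$ and $f=\mathcal F(w,s)$, where
\begin{align*}
\mathcal F(w,s)={}&-\cR-w\cdot\na w-\na\big(h(\rho+\kappa s)-h(\rho)-s\big)\\
&+\e^2\Big(\frac1{\rho+\kappa s}-\frac1\rho\Big)\cL w+\e^2\Big(\frac1{\rho+\kappa s}-\frac1\rho+\frac{\kappa s}{\rho^2}\Big)\cL U .
\end{align*}
The main linear result, proved in Section \ref{sec3}, is as follows.

\begin{proposition}\label{proplin}
There is a number $K$, independent of $N$, with the following property for small $\e$. Let $\tilde w\in H^3\cap H^1_0$ with $\|\tilde w\|_{H^3}\le\e^K$, let $f\in H^1$, and let $g\in H^2$ with $\int_Bg=0$. Then \eqref{lin} has a unique solution in $H^3\times H^2$, and
\[
\|w\|_{H^3}+\|s\|_{H^2}\le\e^{-K}\big(\|f\|_{H^1}+\|g\|_{H^2}\big).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm1}}
The first assertion is contained in Lemma \ref{lemdio}. Since $H^2$ is an algebra and $H^2\cdot H^1\subset H^1$, we can enlarge $K$, independently of $N$, so that
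\[
\|\mathcal F(\tilde w,\tilde s)\|_{H^1}\ls\e^N+\e^{-K}\big(\|\tilde w\|_{H^3}+\|\tilde s\|_{H^2}\big)^2
\]
on the closed ball $\mathcal B$ of radius $\e^{2K+1}$ in $(H^3\cap H^1_0)\times H^2$. Take $N=3K+2$. To $(\tilde w,\tilde s)\in\mathcal B$ we assign the solution of \eqref{lin} with $f=\mathcal F(\tilde w,\tilde s)$ and $g=0$. Its norm is $O(\e^{2K+2})$, so it lies in $\mathcal B$.

The set $\mathcal B$ is convex and compact in $H^2\times H^1$. Our map is continuous for this topology: if the arguments converge, every limit point of the images solves the limiting linear problem, whose solution is unique. Schauder's theorem gives a fixed point. Now \eqref{main} and the interior convergence follow from \eqref{form} and the Sobolev embedding.\qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec22}
The first assertion is also in Lemma \ref{lemdio}. Suppose that \eqref{main} holds along a sequence. Along a subsequence,
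\[
\e^{-1}(\bu^\e-x^\perp-\chi U_0e_\th)\rightharpoonup w,\qquad \e^{-1}(\rho^\e-\rho_*)\rightharpoonup\kappa_*s
\]
weakly-$*$ in $L^\infty$. Write \eqref{ns} in divergence form and divide by $\e$. In the limit we get $\cA(w,s)=0$ in $\mathcal D'(B)$. The continuity equation may also be tested with any $\eta\in C^\infty(\bar B)$, which gives
\begin{equation}\label{flux}
\int_B(\rho_*w+\kappa_*sx^\perp)\cdot\na\eta+\rho_w\int_\bT D\,\p_\th\eta|_{r=R}\,d\th=0,\qquad D(\th):=\int_0^\infty U_0\,d\zeta .
\end{equation}
The $n$-th mode of $(w,s)$ solves the system \eqref{ode} below with $H_1=H_2=0$. It is bounded, so $r^2s$ is a multiple of $S_n$; any other solution has $s\sim r^{-n}$. Its radial velocity at $r=R$ is then a multiple of $S_n'(R)=0$. Taking $\eta=r^ne^{-in\th}$ in \eqref{flux}, we see that the $n$-th Fourier coefficient of $D$ vanishes.

On the other hand, $D=\int_0^\infty(1-R/\sqrt Q)\,d\xi$, where $Q$ is the solution of \eqref{mises}. By the proof of Lemma \ref{lemP}, $(Q-R^2)/\delta$ decays exponentially, uniformly for small $\delta$. As $\delta\to0$ it therefore tends to $\operatorname{Re}e^{in\th-k\xi}$, where $k^2=in/(\mu R^2)$ and $\operatorname{Re}k>0$. Hence $D/\delta\to(2R^2)^{-1}\operatorname{Re}(k^{-1}e^{in\th})$. This is a contradiction for small $\delta\ne0$.\qed

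\section{Linear stability estimates for the error equations}\label{sec3}

\subsection{An estimate across the sonic line}

\begin{lemma}\label{lemobs}
Let $R/2\le R'\le R$ and $n\ne0$. Let $(w,s)$ be smooth on $\{r\le R'\}$ with angular dependence $e^{in\th}$, and put $(F,G)=\cA(w,s)$. With norms taken over $\{r<R'\}$, set $\mathcal E=\|F\|+\|G\|+|v(R')|$. Then, uniformly in $n$ and $R'$,
\begin{equation}\label{obs}
\|w\|+\|s/r\|\ls\mathcal E+|s(R')| .
\end{equation}
If $|n|\le2$ then $|s(R')|\ls\mathcal E$. If $|n|\ge3$ then
\begin{equation}\label{trace}
|S_{|n|}'(R')|\,|s(R')|\ls\big(|n||S_{|n|}(R')|+|S_{|n|}'(R')|\big)\mathcal E .
\end{equation}
\end{lemma}

\begin{proof}
The angular momentum equation gives $u=-s/r+2iv/n+F\cdot e_\th/(in)$, so it suffices to estimate $v$ and $s/r$. We eliminate $u$ and put $S=r^2s$, $T=\rho_*v/r$. This gives
\begin{equation}\label{ode}
S'=-i\Big(n-\frac4n\Big)\frac{r^3}{\rho_*}T+H_1,\qquad T'=in\frac{\rho_*(1-m)}{r^5}S+H_2,
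\end{equation}
with $|H_1|\ls r^2|F|$ and $|H_2|\ls r^{-2}(|F|+|G|)$.

\emph{The case $|n|\ge3$.} Let $\varpi=\max(r,r^5)$ and
\[
E=(1-4n^{-2})\varpi r^3|T|^2-\varpi\rho_*^2(1-m)r^{-5}|S|^2 .
\]
The terms of order $n$ cancel when $E$ is differentiated, so
\[
E'=(1-4n^{-2})(\varpi r^3)'|T|^2-\big(\varpi\rho_*^2(1-m)r^{-5}\big)'|S|^2+O\big(r(|v|+|s/r|)(|F|+|G|)\big).
\]
By \eqref{base}, $r(\rho_*^2(1-m))'=-(3-\gamma)\rho_*^2m^2$. Hence
\[
-\big(\varpi\rho_*^2(1-m)r^{-5}\big)'=\varpi\rho_*^2r^{-6}\big[4(1-m)\mathbf 1_{r<1}+(3-\gamma)m^2\big].
\]
The bracket has a positive lower bound, since $m\le m(1)=2/(\gamma+1)\le1$ for $r\le1$. Thus
\[
E'\ge cr(|v|^2+|s/r|^2)-Cr(|F|^2+|G|^2).
\]
As $E(0+)=0$, integration gives \eqref{obs}.

Let $(S_{|n|},T_n)$ be the regular solution of the homogeneous system \eqref{ode}, so that $|T_n(R')|$ is comparable to $|S_{|n|}'(R')|/|n|$. We have $(ST_n-TS_{|n|})'=H_1T_n-H_2S_{|n|}$. Integrating this and applying \eqref{obs} to the homogeneous solution, we obtain \eqref{trace}.

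For the remaining modes we use Hardy's inequalities in $L^2(r\,dr)$:
\begin{equation}\label{hardy}
\Big\|r^{-b-1}\!\int_0^r\tau^bf\,d\tau\Big\|\ls\|f\|\ \ (b>0),\qquad
\Big\|r^{b}\!\int_r^{R'}\tau^{-b-1}f\,d\tau\Big\|\ls\|f\|\ \ (b>-1).
\end{equation}

\emph{The case $|n|=2$.} Here $S'=H_1$, so $\|s/r\|+|s(R')|\ls\|F\|$. Integrating the equation for $T$ from $R'$ then gives $\|v\|\ls\mathcal E$.

\emph{The case $|n|=1$.} Put $W=r^3T+in\rho_*S/r$. From \eqref{ode} and \eqref{base},
\[
W'=r^3H_2+\frac{in\rho_*}{r}H_1,\qquad
\Big(\frac sr\Big)'=\frac{3inW}{\rho_*r^3}+\frac{H_1}{r^3},\qquad
v=\frac{W}{\rho_*r^2}-\frac{ins}{r}.
\]
The first identity gives $\|W/r^2\|+|W(R')|\ls\mathcal E$. The third, at $r=R'$, gives $|s(R')|\ls\mathcal E$. The second then bounds $\|s/r\|$, and the third bounds $\|v\|$.
\end{proof}

\subsection{Higher derivatives}
We combine tangential estimates, as in Matsumura--Nishida \cite{MN}, with the effective viscous flux, as in Novotn\'y--Padula \cite{NP}. Let $b\in H^3$ be a vector field tangent to $\p B$, let $\beta\in H^2$ and $\tau\ge0$, and consider
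\begin{equation}\label{model}
-\cL w+\na P=f,\qquad \dv w+b\cdot\na P+(\beta+\tau)P=g,\qquad w|_{\p B}=0 .
\end{equation}

\begin{lemma}\label{lemmodel}
There is $\eta>0$ such that the following holds if $\|b\|_{W^{2,4}}+\|\beta\|_{H^2}\le\eta$. For $k=1,2$, every solution in $H^{k+1}\times H^k$ satisfies
\begin{equation}\label{modelest}
\|w\|_{H^{k+1}}+\|P\|_{H^k}\ls\|f\|_{H^{k-1}}+\|g\|_{H^k}+\|P\| .
\end{equation}
The map $(w,P)\mapsto(f,g)$ is Fredholm of index zero from
\[
\mathcal X=\{(w,P)\in(H^3\cap H_0^1)\times H^2:\ b\cdot\na P\in H^2\},
\]
with the graph norm, to $H^1\times H^2$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\|f\|_{H^{k-1}}+\|g\|_{H^k}+\eta\|P\|_{H^k}+\|P\|_{H^{k-1}}$. Commutators of $b\cdot\na$ with derivatives of order at most $k$, applied to $P$, are $O(\eta\|P\|_{H^k})$ in $L^2$, and the same bound holds for $\|\beta P\|_{H^k}$. By Friedrichs' lemma, $2\int\phi\, b\cdot\na\phi=-\int\phi^2\dv b$ whenever $\phi$ and $b\cdot\na\phi$ are in $L^2$.

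Apply $\p_\th^k$ to \eqref{model} and test with $(\p_\th^kw,\p_\th^kP)$. The term with $\tau$ has a good sign. Using also Ne\v cas' inequality for $\p_\th^kP$, we get
\[
\|\na\p_\th^kw\|+\|\p_\th^kP\|\ls\mathcal D:=\mathcal E+(\mathcal E\|P\|_{H^k})^{1/2}.
\]
The flux $\Pi=P-(1+\lambda)\dv w$ and the vorticity $\omega=\curl w$ solve the Cauchy--Riemann system $\na\Pi-\na^\perp\omega=f$. Regularity for $\cL$ gives $\|(\Pi,\omega)\|_{H^{k-1}}\ls\mathcal E$. Near the wall the system expresses radial derivatives through angular ones, and in the interior it is elliptic. Hence $\|\Pi\|_{H^k}\ls\mathcal D$. Next,
\[
P+(1+\lambda)\big(b\cdot\na P+(\beta+\tau)P\big)=\Pi+(1+\lambda)g,
\]
and the $H^k$ energy estimate for this equation gives $\|P\|_{H^k}\ls\mathcal D$. So $\|P\|_{H^k}\ls\mathcal E$. For small $\eta$, interpolation and regularity for $\cL$ yield \eqref{modelest}.

By \eqref{modelest} the map is semi-Fredholm for each $\tau\ge0$, so its index does not depend on $\tau$. For large $\tau$, integration along the flow of $b$ inverts $b\cdot\na+\beta+\tau$ on $H^2$ with norm $O(1/\tau)$. Then \eqref{model} is uniquely solvable by contraction, and the index is zero.
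\end{proof}

With $P=\e^{-2}\rho s$, the equations in \eqref{lin} take the form \eqref{model} with $\tau=0$,
\[
b=\e^2\kappa\rho^{-2}(U+\tilde w),\qquad \beta=\e^2\rho^{-1}\dv\big(\kappa\rho^{-1}(U+\tilde w)\big),
\]
and right-hand sides
\begin{equation}\label{rhs}
\e^{-2}\big[\rho(f-U\cdot\na w-w\cdot\na U-qs)+s\na\rho\big],\qquad \rho^{-1}(g-w\cdot\na\rho).
\end{equation}
If $\|\tilde w\|_{H^3}\le1$, then \eqref{form} gives $\|b\|_{W^{2,4}}+\|\beta\|_{H^2}\ls\e^{1/4}$, so the lemma applies. When $\tilde w=0$ and $g=0$, the case $k=1$, together with \eqref{bounds} and $\|w/d\|\ls\|\na w\|$, shows that
\begin{equation}\label{grads}
\|\na s\|\ls\|\na w\|+\|s\|+\|f\| .
\end{equation}

\subsection{The basic estimate}

\begin{proposition}\label{propbasic}
For small $\e$, every solution $(w,s)\in H^2\times H^2$ of \eqref{lin} with $\tilde w=0$ and $g=0$ satisfies
\[
\sqrt\e\|\na w\|+\|w\|+\|s\|\ls\e^{-2}\|f\| .
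\]
\end{proposition}

\begin{proof}
Let $A=\sqrt\e\|\na w\|$ and $\ell=\e^{-1/2}\|\fe(w,s)\|$. If the claim fails, there is a sequence $\e\to0$ of solutions with
\begin{equation}\label{contra}
A+\ell+\|w\|+\|s\|=1,\qquad \|f\|=o(\e^2).
\end{equation}
We show that each of the four terms tends to zero along a subsequence. By \eqref{grads}, $\sqrt\e\|\na s\|\ls1$.

The mass flux $j=\rho w+\kappa sU$ equals $\na^\perp\psi$, with $\psi=0$ on $\p B$. In particular
\begin{equation}\label{psi}
\rho v=-\psi_\th/r-\kappa sZ^r,\qquad \|\fe^2\psi\|_{L^2(r>R/2)}\ls\e\|\fe\psi_r\|\ls\e^{3/2}\ell .
\end{equation}
The momentum equation reads
\begin{equation}\label{mom}
\Omega(\p_\th w+2w^\perp)+(\Omega_\th u+r\Omega_rv)e_\th+\na s=\e^2\rho^{-1}\cL w+f_1,
\end{equation}
where $f_1=f-Z\cdot\na w-w\cdot\na Z-qs$ satisfies $\|f_1\|\ls\sqrt\e$ by \eqref{bounds}. The only large coefficient is $\Omega_r=O(\e^{-1}\fe^4)$. By \eqref{psi},
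\begin{equation}\label{large}
r\Omega_rv=-\p_\th(\Omega_r\psi/\rho)+O_{L^2}(\sqrt\e).
\end{equation}
So the angular component of \eqref{mom} can be written as
\begin{equation}\label{z}
z:=r\Omega u+s-r\Omega_r\psi/\rho,\qquad z_\th=\e^2r\rho^{-1}\cL w\cdot e_\th+f_2,\qquad\|\fe f_2\|\ls\sqrt\e .
\end{equation}

\medskip
{\bf\noindent Step 1. Reduction to the inviscid operator.}
Let $J$ be the convolution with a standard radial mollifier supported in $|x|\le\e$, and let $P_L$ be the projection onto the modes $|n|\le L$. These operators commute with each other and with $\p_\th$. We claim that, with $R'=R-\e$,
\begin{equation}\label{moll}
\|\cA(JP_Lw,JP_Ls)\|_{L^2(r<R')}\ls\sqrt\e\,(L\ell+1).
\end{equation}
Indeed, \eqref{mom}, \eqref{large}, \eqref{bounds} and $\dv j=0$ give
\begin{align*}
\p_\th w+2w^\perp+\na s&=\p_\th\big[(1-\Omega)w+\rho^{-1}\Omega_r\psi e_\th\big]+\e^2\rho^{-1}\cL w+O_{L^2}(\sqrt\e),\\
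\dv(\rho_*w)+\kappa_*\p_\th s&=\p_\th\big[(1-\Omega)\kappa_*s\big]-\dv\big[(\rho-\rho_*)w+s(\kappa-\kappa_*)U+s\kappa_*Z\big].
\end{align*}
The two expressions under $\p_\th$ are $O_{L^2}(\sqrt\e\ell)$, and the last divergence is $O_{L^2}(\sqrt\e)$. The term $J(\e^2\rho^{-1}\cL w)$ and the commutator of $J$ with $\cA$ are both bounded by $C\e\|\na(w,s)\|\ls\sqrt\e$. This proves \eqref{moll}. We also note that
\begin{equation}\label{Jtrace}
\|J(w,s)\|_{L^2(r=R')}\ls\e^{-1/2}\|(w,s)\|_{L^2(d<2\e)}\ls\ell .
\end{equation}

\medskip
{\bf\noindent Step 2. The weak limit in the layer is zero.}
In this step and the next we regard $u,v,s,z$ and $\Psi=\psi/\e$ as functions of $(\th,\zeta)\in\Sigma=\bT\times(0,\zeta_0)$, with $\zeta_0$ arbitrary. These functions and their $\zeta$-derivatives are bounded in $L^2(\Sigma)$, and so are $\e\p_\th(u,v,s,\Psi)$. With $\kappa_w=\kappa_*(R)$ and errors in $L^2(\Sigma)$,
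\begin{equation}\label{rel}
\begin{gathered}
-\Psi_\zeta=\rho_wu+\kappa_w\bU s+o(1),\qquad \rho_wv=-\e\Psi_t+o(1),\\
z=\bU u+s+\rho_w^{-1}\bU_\zeta\Psi+o(1).
\end{gathered}
\end{equation}
The viscous term $\e^2\rho^{-1}\cL w$ has the form $\p_\zeta g_1+\e\p_\th g_2+g_3$, where $g_i$ denotes quantities bounded in $L^2(\Sigma)$. The radial component of \eqref{mom} is therefore
\begin{equation}\label{rad}
s_\zeta=\e\bU v_t+\e(\p_\zeta g_1+\e\p_\th g_2+g_3).
\end{equation}
Pass to a subsequence which converges weakly for every $\zeta_0$. By \eqref{rel} and \eqref{rad}, $v\rightharpoonup0$ and $s\rightharpoonup s_\infty(\th)$, independent of $\zeta$.

Fix $n\ne0$. Up to $o(1)$, the $n$-th Fourier coefficients of $Jw\cdot e_r$ and $Js$ on $r=R'$ are averages of those of $v$ and $s$ against a fixed probability density on $0<\zeta<2$. They tend to $0$ and to the $n$-th coefficient of $s_\infty$, respectively. Since $M$ is not resonant, \eqref{moll} and the trace bounds of Lemma \ref{lemobs} show that this coefficient vanishes. The mean of $s_\infty$ vanishes too, because $\av{\kappa s}=0$ at $\zeta=0$. Thus $s_\infty=0$.

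Let $\varphi$ be the weak limit of $-\Psi/\rho_w$. Then $u\rightharpoonup\varphi_\zeta$, and by \eqref{psi} we have $r\Omega_rv\to-\bU_\zeta\varphi_t$ in distributions. The angular component of $f_1$ tends to $\Phi_t\varphi_{\zeta\zeta}$. So the angular component of \eqref{mom} becomes
\begin{equation}\label{linP}
\mathcal P\varphi:=\bU\varphi_{\zeta t}+\bU_t\varphi_\zeta-\bU_\zeta\varphi_t-\Phi_t\varphi_{\zeta\zeta}-\mu\varphi_{\zeta\zeta\zeta}=0 .
\end{equation}
Moreover $\varphi=\varphi_\zeta=0$ at $\zeta=0$, and $\varphi_{\zeta\zeta}\in L^2(\bT\times\mathbb R_+)$ since $A\le1$. By Lemma \ref{lemLP}, $\varphi=0$.

\medskip
{\bf\noindent Step 3. Strong convergence in the layer.}
By \eqref{z}, $\p_\th(z-\e g_2)$ is bounded in $L^2_\th H^{-1}_\zeta$ for some $g_2$ bounded in $L^2(\Sigma)$. By the Aubin--Lions lemma $z$ is precompact in $L^2_\th H^{-1}_\zeta$. It is also bounded in $L^2_\th H^1_\zeta$ and tends weakly to zero. Hence
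\[
z\to0\ \text{ in }L^2(\Sigma),\qquad s|_{\zeta=0}=z|_{\zeta=0}\to0\ \text{ in }L^2(\bT).
\]
Eliminating $u$ from \eqref{rel}, we find $\Psi_\zeta=c_1\Psi+c_2s+o(1)$ with fixed smooth coefficients $c_1,c_2$.

Let $\Lambda>1$, and let $\mathcal Q$ be the Fourier multiplier with symbol $\phi(\e n/\Lambda)$, where $\phi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Its commutator with a fixed smooth function is $O(\e)$ on $L^2(\bT)$. For fixed $\Lambda$, we get from \eqref{rel} and \eqref{rad}
\[
(\mathcal Q\Psi)_\zeta=c_1\mathcal Q\Psi+c_2\mathcal Qs+o(1),\qquad
(\mathcal Qs)_\zeta=-\rho_w^{-1}\bU(\e\p_t)^2\mathcal Q\Psi+\p_\zeta(\e\mathcal Qg_1)+o(1).
\]
The second equation shows that $\e\mathcal Qg_1$ is bounded in $L^2_\th H^1_\zeta$. It tends to zero in $L^2(\Sigma)$, hence also in $L^\infty_\zeta L^2_\th$. On the range of $\mathcal Q$ the operator $(\e\p_t)^2$ has norm $O(\Lambda^2)$. The data at $\zeta=0$ tend to zero, so Gronwall's inequality in $L^2(\bT)$ gives $\mathcal Q\Psi\to0$ and $\mathcal Qs\to0$. By \eqref{rel}, $\mathcal Qu\to0$ and $\mathcal Qv\to0$ as well.

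The bound on $\e\p_\th(u,v,s)$ gives $(1-\mathcal Q)(u,v,s)=O(1/\Lambda)$. As $\Lambda$ is arbitrary, $(u,v,s)\to0$ in $L^2(\Sigma)$. Finally $\|(u,v,s)(\cdot,\zeta)\|_{L^2(\bT)}\ls1+\sqrt\zeta$ for $\zeta\le R/(2\e)$, and $\fe$ is exponentially small for $r<R/2$. We conclude that
\[
\ell\to0 .
\]

\medskip
{\bf\noindent Step 4. The nonzero modes.}
Take $L=\Lambda/\sqrt\e$, and sum the square of \eqref{obs} over $1\le|n|\le L$. By \eqref{moll} and \eqref{Jtrace},
\[
\|JP_L(w,s)_{\neq}\|_{L^2(r<R')}\ls\Lambda\ell+\sqrt\e\to0 .
\]
Removing $J$ and $P_L$ costs $C(\e+L^{-1})\|\na(w,s)\|\ls\sqrt\e+\Lambda^{-1}$. The strip $r>R'$ contributes $O(\sqrt\e\ell)$. Therefore $\|(w,s)_{\neq}\|\to0$. Averaging the identity in \eqref{psi}, we also get $\|\av v\|\ls\e$.

\medskip
{\bf\noindent Step 5. The energy estimate.}
Let $W=1/\Omega$. Multiply the momentum equation by $W\rho w$ and the continuity equation by $Ws$, add, and integrate. The result is
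\begin{align*}
-\e^2\!\int Ww\cdot\cL w={}&\frac12\int(\rho|w|^2+\kappa s^2)U\cdot\na W+\int W\rho\,w\cdot(f-qs)\\
&-\int W\Big[\rho w\cdot(w\cdot\na Z)+\frac12s^2\dv(\kappa U)\Big]
-\int\frac{\rho\,w\cdot\na\Omega}{\Omega^2}(r\Omega u+s).
\end{align*}
Since $|\na W|\ls\e^{-1}\fe^4$, the left side is at least $c\e A^2-C\e\ell$. Since $|U\cdot\na W|\ls\fe^4$ and $|q|\ls\e^3+\fe^4$, the first two integrals on the right are $o(\e)$.

We have $\dv(\kappa U)=\rho U\cdot\na(\kappa/\rho)$ and $U\cdot\na h(\rho)=\e(\p_\th s_1+x\cdot w_1)+O(\e^2+\e\fe^4)$. So the third integral equals
\[
\e\int\big[\rho_*w\cdot(w\cdot\na w_1)+a_1s^2\big]+O(\e^2+\e\ell^2),
\]
where $a_1$ is bounded and $\av{a_1}=0$. The coefficient of $u^2$ in $w\cdot(w\cdot\na w_1)$ is $r^{-1}(\p_\th(w_1\cdot e_\th)+w_1\cdot e_r)$, which also has zero mean. Every surviving term thus contains $u_{\neq}$, $s_{\neq}$ or $v$. By Step 4 the third integral is $o(\e)$.

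In the last integral the part containing $\Omega_\th$ is $O(\e\ell^2)$. In the part containing $\Omega_r$ we insert \eqref{psi}; the term with $Z^r$ is again $O(\e\ell^2)$. Put $\alpha=\Omega_r/(r\Omega^2)$. What is left is
\[
\int\alpha\psi_\th\Big(z+\frac{r\Omega_r}{\rho}\psi\Big)
=-\int\alpha_\th\psi z-\int\alpha\psi z_\th-\frac12\int\p_\th\Big(\frac{\alpha r\Omega_r}{\rho}\Big)\psi^2 .
\]
By \eqref{psi} and $\|\fe z\|\ls\sqrt\e\ell$, the first and third terms are $O(\e\ell^2)$. In the second we use \eqref{z} and integrate the viscous term by parts:
\[
\Big|\int\alpha\psi z_\th\Big|\ls\e^2\|\na(\alpha r\rho^{-1}\psi e_\th)\|\,\|\na w\|+\e^{-1}\cdot\e^{3/2}\ell\cdot\sqrt\e\ls\e\ell .
\]
Here we used $\|\na(\alpha r\rho^{-1}\psi e_\th)\|\ls\e^{-1/2}\ell$. Altogether $\e A^2=o(\e)$, that is, $A\to0$.

\medskip
{\bf\noindent Step 6. The zero mode.}
Let $u_0=\av u$. To estimate it we average Bernoulli's law along the streamlines of $U$, as in Batchelor's argument \cite{Ba}. Write $\rho_*x^\perp=\na^\perp\psi_*$ and $\rho U=\na^\perp\psi^a$, with both stream functions vanishing on $\p B$. Let $B^a=|U|^2/2+h(\rho)$. Then $\rho U\cdot\na B^a=\e^2U\cdot\cL U+\rho U\cdot\cR$, and the scalar product of the momentum equation in \eqref{lin} with $\rho U$ can be written as
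\[
\rho U\cdot\na(U\cdot w+s)+j\cdot\na B^a=\e^2(U\cdot\cL w+w\cdot\cL U)+\rho U\cdot f+j\cdot\cR .
\]
Multiply by a function $\Gamma=\Gamma(\psi^a)$ and integrate. The first term drops out, and $\int\Gamma j\cdot\na B^a=-\int\Gamma'\psi\,\rho U\cdot\na B^a$. With $Y=\Gamma(\psi^a)U$ we obtain
\begin{equation}\label{PB}
-\int Y\cdot\cL w=\int(\Gamma w+\Gamma'\psi U)\cdot\cL U+\e^{-2}\int\big[\Gamma\rho U\cdot f+(\Gamma j+\Gamma'\psi\rho U)\cdot\cR\big].
\end{equation}

Let $r_0=C_0\sqrt\e$ with $C_0$ large. Choose $\Gamma$ so that $Y_*=\Gamma(\psi_*)x^\perp$ solves $-\Delta Y_*=\mathbf 1_{r>r_0}u_0e_\th$ and vanishes on $\p B$. Explicitly, $\Gamma(0)=0$ and
\[
\frac{d}{dr}\Gamma(\psi_*)=-r^{-3}\int_0^r\tau^2u_0\mathbf 1_{\tau>r_0}\,d\tau .
\]
Let $\psi^\vartheta=\psi_*+\vartheta(\psi^a-\psi_*)$ for $0\le\vartheta\le1$. We have $|\na(\psi^a-\psi_*)|\ls\e+\fe^4\mathbf 1_{r>R/2}$, hence $|\psi^a-\psi_*|\ls\e$. Also $\p_r\psi^\vartheta$ is comparable to $r$ for $r>r_0/2$. If $C_0$ is large, $\Gamma'(\psi^\vartheta)$ vanishes for $r<r_0/2$, and elsewhere $r\mapsto\psi_*^{-1}(\psi^\vartheta)$ is bi-Lipschitz and comparable to $r$. So \eqref{hardy} and a change of variables give
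\begin{equation}\label{Gam}
\|\Gamma(\psi^\vartheta)\|+\|r\Gamma'(\psi^\vartheta)\|+\|r^3\Gamma''(\psi^\vartheta)\|
+\sup_{r>R/2}\Big(\frac{|\Gamma(\psi^\vartheta)|}{d}+|\Gamma'(\psi^\vartheta)|\Big)\ls\|u_0\| .
\end{equation}
Next,
\begin{align*}
|\na(Y-Y_*)|\ls{}&(\e+\e^{-1}\fe^4\mathbf 1_{r>R/2})|\Gamma(\psi^a)|+(\e+\fe^4\mathbf 1_{r>R/2})|\Gamma'(\psi^a)|\\
&+\e\int_0^1\big(|\Gamma'(\psi^\vartheta)|+r^2|\Gamma''(\psi^\vartheta)|\big)d\vartheta .
\end{align*}
Since $\e\ls\sqrt\e\,r$ on the support of $\Gamma'(\psi^\vartheta)$, it follows that $\|\na(Y-Y_*)\|\ls\sqrt\e\|u_0\|$. As $\dv Y_*=0$, the left side of \eqref{PB} equals $\|\mathbf 1_{r>r_0}u_0\|^2+O(A\|u_0\|)$. By \eqref{bounds}, \eqref{psi}, \eqref{Gam} and $N\ge3$, the right side is at most $C(\ell+\e+\e^{-2}\|f\|)\|u_0\|$. Moreover $\|\mathbf 1_{r<r_0}u_0\|\le r_0\|u_0/r\|\ls A$. Hence $\|u_0\|\to0$, and so $\|w\|\to0$.

The zero mode of \eqref{moll} now shows that $\na J\av s\to0$ in $L^2(r<R')$. By \eqref{Jtrace} the boundary value of $J\av s$ tends to zero. As in Step 4, this gives $\|\av s\|\to0$. We have contradicted \eqref{contra}.
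\end{proof}

\subsection{Proof of Proposition \ref{proplin}}
In this proof $C$ in an exponent denotes a number independent of $N$. Let $(w,s)\in H^3\times H^2$ solve \eqref{lin}. The function $g'=g-\dv(\kappa s\tilde w)\in H^1$ has zero integral. By solving a Stokes problem we find $w''\in H^2\cap H_0^1$ with $\dv(\rho w'')=g'$ and $\|w''\|_{H^2}\ls\e^{-C}\|g'\|_{H^1}$. Proposition \ref{propbasic}, applied to $(w-w'',s)$, gives
\[
\|w\|_{H^1}+\|s\|\ls\e^{-C}\big(\|f\|+\|g\|_{H^1}+\|\tilde w\|_{H^3}\|s\|_{H^2}\big).
\]
By \eqref{modelest} with $k=2$, \eqref{rhs} and interpolation,
\[
\|w\|_{H^3}+\|s\|_{H^2}\ls\e^{-C}\big(\|f\|_{H^1}+\|g\|_{H^2}+\|w\|_{H^1}+\|s\|\big).
\]
For $K$ large, these two inequalities give the stated estimate, and hence uniqueness.

The terms in \eqref{rhs} which contain $(w,s)$ define a compact operator from $\mathcal X$ to $H^1\times H^2$. So the two equations in \eqref{lin} define a Fredholm operator of index zero between these spaces. Its range lies in $\{\int g=0\}$. If we restrict the target to this hyperplane and the domain to the hyperplane $\av{\kappa s}|_{r=R}=0$, the index is unchanged. Existence thus follows from uniqueness.\qed

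\section{Construction of approximate solutions}\label{sec4}

Let $\mathcal S$ be the space of smooth functions on $\bT\times[0,\infty)$ all of whose derivatives decay exponentially.

\subsection{The boundary layer equations and their solvability}
We use the von Mises variable $\xi=\Phi(\th,\zeta)$; see \cite{OS,Kim}.

\begin{lemma}\label{lemP}
Problem \eqref{prandtl} has a solution with $\bU\ge\min a$ and $U_0\in\mathcal S$.
\end{lemma}

\begin{proof}
In the variables $(\th,\xi)$ the equation for $Q=\bU^2$ is
\begin{equation}\label{mises}
Q_t=\mu\sqrt Q\,Q_{\xi\xi},\qquad Q|_{\xi=0}=a^2 .
\end{equation}
Consider it first for $0<\xi<L$, with $Q=R^2$ at $\xi=L$. By the maximum principle the period map preserves the bounds $\min a^2\le Q\le\max a^2$, and under these bounds the equation is uniformly parabolic. Schauder's theorem gives a periodic solution, which is smooth. Since $\mu Q_{\xi\xi}=2(\sqrt Q)_t$, the mean $\av Q$ is affine in $\xi$. By \eqref{norm} it equals $R^2$. Letting $L\to\infty$, we get a periodic solution on the half-line with bounded derivatives and $\av Q=R^2$.

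Comparison with affine functions of $\xi$ shows that the extrema of $Q$ over $\{\xi\ge k\}$ are attained on $\xi=k$. Apply the parabolic Harnack inequality on $\bT\times(k,k+2)$ to the differences between $Q$ and these extrema. By periodicity, the oscillation of $Q$ on $\xi=k+1$ is at most a fixed fraction of its oscillation on $\xi=k$. The fraction depends only on $\mu$, $R$ and the bounds on $a$. Thus $Q-R^2\in\mathcal S$. Finally, define $\Phi$ by $\zeta=\int_0^\Phi Q^{-1/2}d\xi$.
\end{proof}

\begin{lemma}\label{lemLP}
Let $\mathcal P$ be the operator in \eqref{linP}.
\begin{enumerate}
\item If $\mathcal P\varphi=0$, $\varphi_{\zeta\zeta}\in L^2(\bT\times\mathbb R_+)$ and $\varphi=\varphi_\zeta=0$ at $\zeta=0$, then $\varphi=0$.
\item For $F\in\mathcal S$ and $b\in C^\infty(\bT)$, there are a solution of $\mathcal P\varphi=F$ with $(\varphi,\varphi_\zeta)|_{\zeta=0}=(0,b)$ and a constant $l$ such that $\varphi_\zeta-l\in\mathcal S$.
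\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\bU\varphi_\zeta-\bU_\zeta\varphi$, so that $\varphi=\bU\int_0^\zeta X\bU^{-2}$. The function $X$ is the variation of $Q/2$ at fixed $\xi$. In the variables $(\th,\xi)$, the equation $\mathcal P\varphi=F$ therefore becomes
\[
(X/\bU)_t-\mu X_{\xi\xi}=F/\bU .
\]
Its solutions are smooth for $\xi>0$, and Kato's inequality gives
\begin{equation}\label{kato}
\mu\av{|X|}_{\xi\xi}\ge-\av{|F|/\bU}.
\end{equation}
In case (1), $\av{|X|}$ is convex, nonnegative and zero at $\xi=0$. Also $\int_0^L\av{|X|}\,d\xi=O(L^{3/2})$. Hence $X=0$.

For (2), consider the periodic problem on $0<\xi<L$ with $X=ab$ at $\xi=0$ and $X_\xi=0$ at $\xi=L$. By \eqref{kato},
\[
\av{|X|}\le\av{|ab|}+\mu^{-1}\int_0^\infty\xi\av{|F|/\bU}\,d\xi .
\]
This gives uniqueness, and existence follows from the Fredholm alternative. Letting $L\to\infty$ and using local parabolic estimates, we get a solution on the half-line with all derivatives bounded. It satisfies
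\[
R^{-1}X_t-\mu X_{\xi\xi}=F/\bU+\big((R^{-1}-\bU^{-1})X\big)_t\in\mathcal S .
\]
Solving this equation mode by mode shows that $X$ differs from a constant by an element of $\mathcal S$. The same is then true of $\varphi_\zeta$.
\end{proof}

\subsection{The linearized Euler equations and their solvability}
We call a vector field \emph{azimuthal} if it has the form $\phi(r)e_\th$.

\begin{lemma}\label{lemE}
Let $F,G$ be smooth on $\bar B$, and let $b\in C^\infty(\bT)$ have zero mean. There are a smooth azimuthal field $\mathbf k$, determined by $(F,G)$, and a smooth pair $(w,s)$ such that
\[
\cA(w,s)=(F+\mathbf k,G),\qquad v_{\neq}|_{r=R}=b .
\]
One may add to $(w,s)$ any pair $(\phi e_\th,\,2\int_0^r\phi+{\rm const})$ with $\phi e_\th$ smooth.
\end{lemma}

\begin{proof}
For the zero mode take $r\rho_*v=\int_0^r\tau G\,d\tau$, $u=0$, $s'=F\cdot e_r$ and $\mathbf k=(2v-F\cdot e_\th)e_\th$.

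For a mode $n\ne0$ the system is equivalent to
\begin{gather*}
ins=x^\perp\cdot F-in\,x^\perp\cdot w-2x\cdot w,\\
\dv(\rho_*w)=G-in\kappa_*s,\qquad in\curl w+2\dv w=\curl F,
\end{gather*}
because a curl-free field of mode $n$ with no angular component is zero. With the boundary condition, this is a compact perturbation of the div--curl problem, and its $L^2$ solutions are smooth. Lemma \ref{lemobs} and \eqref{dio} give
\[
\|(w,s)\|\ls n^2\big(\|F\|+\|G\|+\|b\|_{L^2(\bT)}\big).
\]
So the problem is uniquely solvable. By iterating the div--curl estimate, each Sobolev norm of the solution is bounded by a power of $|n|$ times a Sobolev norm of the data. Hence the Fourier series converges in $C^\infty(\bar B)$.
\end{proof}

In the rest of this section we regard $\rho$ as a function of $h$ and write \eqref{ns} as
\[
\mathsf M:=\bu\cdot\na\bu+\na h-\e^2\rho^{-1}\cL\bu=0,\qquad \mathsf C:=\dv(\rho\bu)=0 .
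\]
Away from the wall we expand
\[
\bu=x^\perp+\sum_{j\ge1}\e^jw_j,\qquad h=h_*+\sum_{j\ge1}\e^js_j,\qquad w_j=u_je_\th+v_je_r .
\]
If the equations hold up to order $j-1$, those of order $j$ read $\cA(w_j,s_j)=(F_j,G_j)$, with data determined by the earlier terms. Let $\mathbf k_j$ be the corresponding field in Lemma \ref{lemE}. We need $\mathbf k_j=0$. Since $F_1=0$ and $G_1=0$, we have $\mathbf k_1=0$ and $\av{v_1}=0$.

\begin{lemma}\label{lemk}
We have $\mathbf k_2=0$. For $j\ge1$, the field $\mathbf k_{j+2}$ depends only on the terms of order at most $j$. If $(\phi e_\th,\,2\int_0^r\phi+{\rm const})$ is added to $(w_j,s_j)$, then $\mathbf k_{j+2}$ changes by $-\rho_*^{-1}\Delta(\phi e_\th)$.
\end{lemma}

\begin{proof}
Let $j\ge0$, suppose that the equations hold up to order $j+1$, and choose the term of order $j+2$ by Lemma \ref{lemE}. Modulo $\e^{j+3}$ we then have $\mathsf M=\e^{j+2}\mathbf k_{j+2}$ and $\rho\bu=\na^\perp\psi$, for a formal series $\psi=\psi_*+O(\e)$. Let $\Gamma\in C_c^\infty(\psi_*((0,R)))$. The term $\Gamma(\psi)\rho\bu\cdot\na(|\bu|^2/2+h)$ integrates to zero modulo $\e^{j+3}$. Testing $\mathsf M$ with $\Gamma(\psi)\rho\bu$, we find that
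\[
\int\Gamma(\psi_*)\rho_*x^\perp\cdot\mathbf k_{j+2}\quad\text{is the coefficient of $\e^j$ in}\quad-\int\Gamma(\psi)\,\bu\cdot\cL\bu .
\]
Since $\cL x^\perp=0$, this coefficient vanishes for $j=0$. For $j\ge1$ it equals $-\int\Gamma(\psi_*)x^\perp\cdot\cL w_j$ plus terms involving only the orders below $j$. As $\Gamma$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Matching}
To the outer series for $\bu$ and $h$ we add, respectively,
\[
\chi\sum_{j\ge0}\e^j(U_je_\th+\e V_je_r),\qquad \chi\sum_{j\ge0}\e^{j+1}H_j,\qquad U_j,V_j,H_j\in\mathcal S .
\]
The layer equations are obtained by subtracting the outer equations and expanding all outer terms at $r=R$. At order zero they are solved by $U_0$ from Lemma \ref{lemP} and by
\[
V_0=-\int_\zeta^\infty\p_tU_0,\qquad H_0=\int_\zeta^\infty(2U_0+U_0^2/R).
\]
The conditions at the wall are
\begin{equation}\label{match}
u_j|_{r=R}+U_j|_{\zeta=0}=0,\qquad v_j|_{r=R}+V_{j-1}|_{\zeta=0}=0\qquad(j\ge1).
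\end{equation}
In particular $v_1|_{r=R}+V_0=\Phi_t$.

Let $j\ge1$. Suppose that all terms of index less than $j$ are known, that they satisfy their equations and wall conditions, and that $\mathbf k_j=\mathbf k_{j+1}=0$. This holds for $j=1$.

\emph{The outer term.} By Lemma \ref{lemE}, choose $(w_j,s_j)$ so that the nonzero modes of the second condition in \eqref{match} hold. Its mean then holds automatically. Indeed, for the sum of the terms constructed so far, $\mathsf C$ consists of an outer part $O(\e^{j+1})$ and a layer part $O(\e^j)$ of width $\e$. So the mass flux through $\p B$ is $O(\e^{j+1})$, while its coefficient of $\e^j$ is $2\pi R\rho_w\av{v_j|_{r=R}+V_{j-1}|_{\zeta=0}}$.

Next we solve a Poisson equation for $\phi e_\th$ and use Lemma \ref{lemk} to arrange $\mathbf k_{j+2}=0$. We choose the constant in $s_j$ so that the density condition in \eqref{bc} holds at order $j$. We are still free to add $(cx^\perp,c(r^2-R^2))$, $c\in\mathbb R$, to $(w_j,s_j)$. This affects none of the conditions just imposed.

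\emph{The layer term.} The continuity and angular momentum equations of order $j$ are
\begin{gather*}
\p_tU_j-\p_\zeta V_j=G_j^p,\\
\bU\p_tU_j+(U_j+cR)\bU_t-(V_j+v_{j+1}|_{r=R})\bU_\zeta-\Phi_t\p_\zeta U_j-\mu\p_\zeta^2U_j=F_j^p .
\end{gather*}
Here $F_j^p,G_j^p\in\mathcal S$ are known. They do not depend on $c$, since the added pair changes neither $v_j$ nor $s_j|_{r=R}$. We replace $v_{j+1}|_{r=R}$ by $-V_j|_{\zeta=0}$, which is the value it receives at the next step. Then $\varphi=\int_0^\zeta(U_j+cR)$ has to solve
\[
\mathcal P\varphi=F_j^p-\bU_\zeta\int_0^\zeta G_j^p\in\mathcal S,
\]
and \eqref{match} prescribes $\varphi_\zeta|_{\zeta=0}$ independently of $c$. Lemma \ref{lemLP} gives $\varphi$ and $l$, and we take $c=l/R$. Thus $U_j\in\mathcal S$. We obtain $V_j$ by integrating the continuity equation from infinity. The radial equation of order $j$ prescribes $\p_\zeta H_j\in\mathcal S$, and we integrate it in the same way. This completes the induction.

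\subsection{Proof of Proposition \ref{propapp}}
Let $j_0=N+10$. Keep $w_j,s_j,U_j$ for $j\le j_0$, and $V_j,H_j$ for $j<j_0$. By \eqref{match} the velocity condition in \eqref{bc} holds exactly, and Taylor's formula gives $\|(\mathsf M,\mathsf C)\|_{C^k}\ls\e^{j_0-k}$. Adding a constant of size $O(\e^{j_0+1})$ to $h$ makes the density condition exact.

Since the velocity is tangent to the wall, $\int_B\mathsf C=0$. By the regularity theory of the Stokes problem, there is a smooth field $y$ with $\dv y=\mathsf C$, $y|_{\p B}=0$ and $\|y\|_{C^4}\ls\|\mathsf C\|_{H^5}\ls\e^{j_0-5}$. Let $U$ be the truncated velocity minus $y/\rho$. Then $\dv(\rho U)=0$ and $\|\cR\|_{C^1}\ls\e^N$. We put the two corrections into $\e^2w'$ and $\e^2s'$, and take $\sigma$ small enough for the finitely many profiles used.

It remains to bound $\Omega$ from below. Choose $\zeta_1$ so that $|U_0|\le R/4$ for $\zeta\ge\zeta_1$. In that region $\Omega\ge1/2-O(\e)$. For $\zeta\le\zeta_1$ we have $r\Omega=\bU+O(\e)\ge\min a-O(\e)$. The other properties are clear from the construction.\qed

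\section{Appendix}

\begin{lemma}\label{lemdio}
Every $M<1$ and almost every $M\in(1,M_\gamma)$ is admissible. The resonant Mach numbers form a countable dense subset of $(1,M_\gamma)$.
\end{lemma}

\begin{proof}
The functions $S_n$ do not depend on $R$. Let $\mathsf a=r^3/\rho_*$, $\mathsf b=\rho_*(1-m)/r^5$ and $\alpha_n=n-4/n\in[5n/9,n]$. By \eqref{Sn}, the quotient $y_n=S_n'/(\alpha_n\mathsf aS_n)$ satisfies
\[
y_n'=n\mathsf b-\alpha_n\mathsf ay_n^2 .
\]
Condition \eqref{dio} says that $\inf_nn^2|y_n(R)|>0$, where $|y_n|=\infty$ at the zeros of $S_n$.

As long as $m\le1$, equation \eqref{Sn} shows that $S_n$ and $S_n'$ stay positive. So no $M\le1$ is resonant. If $m(R)<1$, there are $c_1,c_2>0$, independent of $n$, such that $y_n'\ge c_2n$ at each point of $[R/2,R]$ where $y_n\le c_1$. Hence $y_n(R)\ge\min(c_1,c_2nR/2)$, and $M$ is admissible.

Let $I$ be a compact interval on which $m>1$. The Pr\"ufer angle, a continuous function with $\tan\vartheta_n=y_n$, satisfies
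\[
\vartheta_n'=n\mathsf b\cos^2\vartheta_n-\alpha_n\mathsf a\sin^2\vartheta_n .
\]
Thus $-Cn\le\vartheta_n'\le-cn$ on $I$. So $y_n$ has finitely many zeros in $I$, and it has one in each subinterval of length $\pi/(cn)$. This proves the claim on resonance. Moreover, the set $\{R\in I:|y_n(R)|\le n^{-2}\}$ is a union of $O(n)$ intervals of length $O(n^{-3})$. By the Borel--Cantelli lemma, almost every $R\in I$ lies in only finitely many of these sets. Every nonresonant such $R$ satisfies \eqref{dio}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} G. K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, J. Fluid Mech. 1 (1956), 177--190.
\bibitem{DIN} T. D. Drivas, S. Iyer and T. T. Nguyen, The Feynman--Lagerstrom criterion for boundary layers, arXiv:2308.15447.
\bibitem{FGLT1} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on a disk, Comm. Math. Phys. 397 (2023), 1103--1161.
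\bibitem{FGLT2} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on an annulus, Adv. Math. 458 (2024).
\bibitem{FL} R. P. Feynman and P. A. Lagerstrom, Remarks on high Reynolds number flows in finite domains, Proc. IX Internat. Congress on Applied Mechanics, vol. 3, 1956, 342--343.
\bibitem{GLZ} C. Gao, Z. Lin and J. Zhao, Prandtl--Batchelor and flux-expulsion selection for steady MHD flows in a disk, arXiv:2608.05994.
\bibitem{GXX} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.
\bibitem{GI} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, Comm. Pure Appl. Math. 76 (2023), 3150--3232.
\bibitem{GN} Y. Guo and T. Nguyen, Prandtl boundary layer expansions of steady Navier--Stokes flows over a moving plate, Ann. PDE 3 (2017), Art. 10.
\bibitem{GW} Y. Guo and Y. Wang, Validity of Prandtl expansion for steady compressible Navier--Stokes--Fourier flows, arXiv:2501.13360.
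\bibitem{Kim} S.-C. Kim, On Prandtl--Batchelor theory of a cylindrical eddy: existence and uniqueness, Z. Angew. Math. Phys. 51 (2000), 674--686.
\bibitem{LYZ} S. Li, T. Yang and Z. Zhang, Structural stability of boundary layers in the entire subsonic regime, preprint, 2025.
\bibitem{MN} A. Matsumura and T. Nishida, Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids, Comm. Math. Phys. 89 (1983), 445--464.
\bibitem{Mo1} C. S. Morawetz, On the non-existence of continuous transonic flows past profiles I, Comm. Pure Appl. Math. 9 (1956), 45--68.
\bibitem{Mo2} C. S. Morawetz, A weak solution for a system of equations of elliptic-hyperbolic type, Comm. Pure Appl. Math. 11 (1958), 315--331.
\bibitem{NP} A. Novotn\'y and M. Padula, $L^p$-approach to steady flows of viscous compressible fluids in exterior domains, Arch. Rational Mech. Anal. 126 (1994), 243--297.
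\bibitem{OS} O. A. Oleinik and V. N. Samokhin, Mathematical Models in Boundary Layer Theory, Chapman and Hall/CRC, 1999.
\bibitem{Pr} L. Prandtl, \"Uber Fl\"ussigkeitsbewegung bei sehr kleiner Reibung, Verhandlungen des III. Internationalen Mathematiker-Kongresses, Heidelberg, 1904, 484--491.
\bibitem{WXY} S. Weng, Z. Xin and H. Yuan, On some smooth symmetric transonic flows with nonzero angular velocity and vorticity, arXiv:2101.00450.
\bibitem{Wo} W. W. Wood, Boundary layers whose streamlines are closed, J. Fluid Mech. 2 (1957), 77--87.
\end{thebibliography}

\end{document}
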